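\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\mfg}{\mathfrak g}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\E}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sC}{\mathsf C}
\newcommand{\sM}{\mathsf M}
\newcommand{\sH}{\mathsf H}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\mathrm{Re}}
\allowdisplaybreaks

\begin{document}

\title{A first-order deconfinement transition for lattice Yang--Mills at large $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
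We prove that $SU(N)$ lattice Yang--Mills theory with the Kogut--Susskind Hamiltonian has a first-order transition in the temperature, in every spatial dimension $d\ge2$, when the 't~Hooft coupling is strong and $N$ is large but finite. The latent heat is of order $N^2$, and the modulus of the Polyakov loop jumps. The proof treats Euclidean time as the time of a Langevin dynamic, and rests on heat kernel bounds and a chessboard estimate.
\end{abstract}

\maketitle

\section{Introduction}

Polyakov \cite{Pol} and Susskind \cite{Sus} predicted that a strongly coupled lattice gauge theory deconfines when it is heated, and Borgs and Seiler \cite{BS} proved that a deconfined phase exists. For $G=SU(N)$ with $N$ large, the transition has long been expected to be of first order, with a latent heat of order $N^2$. In this paper we prove this at strong coupling, in the Hamiltonian setting of \cite{Pol,Sus}.

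We begin with the model. Fix the spatial dimension $d\ge2$, the physical case being $d=3$, and let $\Lambda=(\Z/L\Z)^d$ with $L\ge6$ even. Write $E^+$ and $\mathcal P^+$ for the edges and plaquettes of $\Lambda$, each with one chosen orientation. A configuration is an element $Q=(Q_e)$ of $\cQ=G^{E^+}$. We set $Q_{e^{-1}}=Q_e^{-1}$, and $Q_p$ is the ordered product around the plaquette $p$. The Lie algebra $\mfg=\mathfrak{su}(N)$ carries the inner product
\begin{equation}\label{e:metric}
\langle X,Y\rangle=N\,\Re\,\Tr(XY^*),
\end{equation}
and $\Delta_e$ is the corresponding Laplacian in the variable $Q_e$. The Kogut--Susskind Hamiltonian \cite{KoSu} is the operator on $L^2(\cQ)$ given by
\begin{equation}\label{e:H}
H=-\frac12\sum_{e\in E^+}\Delta_e+V,\qquad V(Q)=-\kappa N\sum_{p\in\mathcal P^+}\Re\,\Tr\,Q_p .
\end{equation}
Here energy is measured in units proportional to the 't~Hooft coupling $g^2N$, and $\kappa$ is a constant multiple of $(g^2N)^{-2}$. So strong coupling means that $\kappa$ is small, independently of $N$.

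An element $W\in G^\Lambda$ acts on $\cQ$ by $(W\cdot Q)_{(x,y)}=W_xQ_{(x,y)}W_y^{-1}$. Let $k_t$ be the kernel of $e^{-tH}$. The partition function at inverse temperature $t$ is the trace of $e^{-tH}$ over gauge invariant states, that is,
\begin{equation}\label{e:Z}
Z_L(t)=\int_{G^\Lambda}\int_{\cQ}k_t(Q,W\cdot Q)\,\dif Q\,\dif W,
\end{equation}
where all integrals use the Haar probability measure. The integrand is positive. We denote by $\mu_{L,t}$ the probability measure that it induces on the variables $W$. The matrix $W_x$ is the holonomy around the thermal circle at $x$, and
\[
u_k(W_x)=N^{-1}\Tr(W_x^k),\qquad k\in\Z,
\]
are the Polyakov loops. The energy per site and the limiting pressure are
\[
e_L(t)=-|\Lambda|^{-1}\partial_t\log Z_L(t),\qquad \varphi(t)=\lim_{L\to\infty}|\Lambda|^{-1}\log Z_L(t).
\]
The limit exists by Lemma~\ref{lem:rep}, and it is convex in $t$. To state the theorem we also set
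\[
t_H=2\log(2d-1).
\]
This is the inverse Hagedorn temperature at $\kappa=0$: a long flux string has energy about $1/2$ per edge and $2d-1$ choices at each step.

\begin{theorem}\label{thm:main}
Let $d\ge2$. There are constants $t_H<t_1<t_2$ and $r,c>0$, depending only on $d$, with the following property. For every $0<\delta<\min(r,c)$ there are $\kappa_0>0$ and $N_0$ such that, for all $N\ge N_0$ and $|\kappa|\le\kappa_0$, there is $t_c\in(t_1,t_2)$ for which
\begin{align}
\liminf_{L\to\infty}e_L(t)&\ge cN^2,&\liminf_{L\to\infty}\mu_{L,t}\big(|u_1(W_0)|\ge r\big)&\ge1-\delta,&&t\in[t_1,t_c),\label{e:hot}\\
\limsup_{L\to\infty}e_L(t)&\le\delta N^2,&\liminf_{L\to\infty}\mu_{L,t}\big(|u_1(W_0)|\le\delta\big)&\ge1-\delta,&&t\in(t_c,t_2].\label{e:cold}
\end{align}
In particular $\varphi$ is not differentiable at $t_c$, and $\varphi'(t_c+)-\varphi'(t_c-)\ge(c-\delta)N^2$.
\end{theorem}

Note that $N$ is fixed while $L\to\infty$. Since $e_L$ is decreasing in $t$, the two energy bounds hold for all $t<t_c$ and all $t>t_c$ respectively. The transition occurs strictly below the temperature $1/t_H$.

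Shen, Smith and Zhu \cite{SSZ} observed that the loop equations of \cite{Cha} come from It\^o's formula for a stationary Langevin dynamic on the group. In \eqref{e:H} such a dynamic is already present: the first term generates it, with no drift, and its time is the Euclidean time. To see what the loop equation says here, keep only its linear part. Then $u=u_1$ is a complex Ornstein--Uhlenbeck process with drift $-u/2$ and invariant density proportional to $e^{-N^2|u|^2}$. By Mehler's formula its kernel on the diagonal is proportional to $\exp(N^2\gamma(e^{-t/2})|u|^2)$, where
\[
\gamma(q)=\frac{2q}{1+q}.
\]
There are $d$ edges per site, so a constant field $u$ has weight $\exp\big(N^2(d\gamma(e^{-t/2})-1)|u|^2\big)$ per site. The exponent changes sign at $t=t_H$, where it vanishes for every $u$. The order of the transition is therefore decided by the nonlinear part of the loop equation, which comes from the splitting of loops. We show that this part cannot destabilize $u=0$ when $t>t_H$, but that it produces a better state at a positive distance from $u=0$.

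The same picture, in which the sign of a quartic term decides the order, was used by Aharony et al.\ \cite{AMMPR} for weakly coupled theories on a small sphere. For earlier physics work on the order of the transition and on its large $N$ limit see \cite{Tho,SY,GN,DP} and the review \cite{BCDP}; for simulations see \cite{LTW}. The hydrodynamic action in Lemma~\ref{lem:lower} is that of Matytsin \cite{Mat} and Gross--Matytsin \cite{GM}.

On the rigorous side, the results of \cite{BS,TY} concern high temperatures and do not determine the order of the transition. First-order transitions were proved by Koteck\'y and Shlosman \cite{KS} for Potts gauge models with many states, and by van Enter and Shlosman \cite{vES} for continuous groups with a specially chosen, sharply peaked plaquette action. We use their chessboard method; see also \cite{BK}. Curvature estimates for the Langevin dynamic were applied to lattice Yang--Mills in \cite{SZZ}, and the heat-kernel action at large $N$ and strong coupling is studied in \cite{Lem}. To our knowledge, the order of the thermal transition has not been established before for any group $SU(N)$.

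We end with the limits of the result. It needs large $N$ and small $\kappa$, so it says nothing about $SU(3)$ or about the continuum limit. The two phases are distinguished by the energy and by $|u_1|$, as is usual at large $N$. We do not study the long-distance correlations of Polyakov loops in either phase.

\section{Preliminaries}\label{sec:pre}

In this section we record the facts that we need about $G$ and about the measure $\mu_{L,t}$. Throughout, $C$ is a constant that depends only on $d$ and may change from line to line, $o(1)$ refers to $N\to\infty$, and $\cN=N^2|\Lambda|$. The Haar measure of $A\subset G$ is $\sigma(A)$.

Let $(v_a)$ be an orthonormal basis of $\mfg$. In the normalization \eqref{e:metric}, the ``magic formulas'' of \cite[Sec.~4]{SSZ} read
\begin{equation}\label{e:magic}
\sum_av_aMv_a=-\frac{\Tr M}{N}I+\frac{M}{N^2},\qquad
\sum_a\Tr(v_aM)\Tr(v_aM')=-\frac{\Tr(MM')}{N}+\frac{\Tr M\,\Tr M'}{N^2}.
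\end{equation}
For $U(N)$ the terms with $N^{-2}$ are absent. On $SU(N)$ it follows that $\sum_av_a^2=-(1-N^{-2})I$ and $\sum_a\mathrm{ad}(v_a)^2=-2$, so the Ricci curvature equals $1/2$.

Let $B$ be a standard Brownian motion in $\mfg$. The Langevin dynamic of the Haar measure is the Stratonovich equation
\begin{equation}\label{e:BM}
\dif W=\dif B\circ W .
\end{equation}
We write $\cL=\Delta/2$ for its generator, $P_t$ for its semigroup, $\Gamma(f)=|\nabla f|^2/2$, and $\Gamma_2$ for the iterated form \cite{BGL}. The curvature gives $\Gamma(P_tf)^{1/2}\le e^{-t/4}P_t(\Gamma(f)^{1/2})$. By Cauchy--Schwarz, for smooth $g$,
\begin{equation}\label{e:grad}
\Gamma\big((P_tg^2)^{1/2}\big)\le e^{-t/2}\|\Gamma(g)\|_\infty .
\end{equation}
If $\mathsf p_t$ is the heat kernel on $G$, then the kernel of $P_t$ on class functions is
\begin{equation}\label{e:K}
K_t(W,W')=\int_G\mathsf p_t(WQW'^{-1}Q^{-1})\,\dif Q=\sum_\lambda e^{-tc_\lambda}\chi_\lambda(W)\overline{\chi_\lambda(W')} .
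\end{equation}
The sum is over irreducible characters, and for a highest weight $\lambda_1\ge\dots\ge\lambda_N$,
\begin{equation}\label{e:cas}
c_\lambda=\frac1{2N}\Big(\sum_i\lambda_i^2-\frac1N\Big(\sum_i\lambda_i\Big)^2+\sum_i\lambda_i(N+1-2i)\Big).
\end{equation}
Put $K_t(W)=K_t(W,W)$. This function is at least $1$, and it is decreasing and log-convex in $t$. By Cauchy--Schwarz,
\begin{equation}\label{e:CS}
K_t(W,W')^2\le K_{t+h}(W)\,K_{t-h}(W'),\qquad |h|<t .
\end{equation}

Let $\rho_W$ be the empirical measure of the eigenvalues of $W$. We equip the compact space of probability measures on the circle with the Wasserstein distance $d_1$ for arc length, and write $u_k(\rho)=\int z^k\,\dif\rho$. Hiai and Petz \cite{HP} proved that, under the Haar measure on $U(N)$, $\rho_W$ satisfies a large deviation principle with speed $N^2$ and rate function
\begin{equation}\label{e:LDP}
\Sigma(\rho)=\sum_{k\ge1}\frac{|u_k(\rho)|^2}{k}.
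\end{equation}
The same holds on $SU(N)$. Indeed, multiplying a Haar element of $SU(N)$ by $e^{i\theta}$, with $\theta$ uniform on $[0,2\pi/N]$, gives a Haar element of $U(N)$ and moves $\rho_W$ by at most $2\pi/N$.

We write $B(\rho,\eta)=\{W:d_1(\rho_W,\rho)<\eta\}$. The map $W\mapsto\rho_W$ is $1$-Lipschitz. So, on either group, mollification gives a smooth class function $\psi=\psi_{\rho,\eta}$ with
\begin{equation}\label{e:cut}
\mathbf 1_{B(\rho,\eta)}\le\psi\le\mathbf 1_{B(\rho,2\eta)},\qquad\Gamma(\psi)\le C\eta^{-2}.
\end{equation}

\begin{lemma}\label{lem:har}
Let $t\ge1$ and $0<\eta\le\pi$. If $d_1(\rho_W,\rho_{\tilde W})\le\eta$ and $d_1(\rho_{W'},\rho_{\tilde W'})\le\eta$, then
\[
K_t(W,W')\le e^{C\sqrt\eta N^2}K_{t+\sqrt\eta}(\tilde W,\tilde W').
\]
In particular $K_t(W)\le e^{CN^2}$.
\end{lemma}

\begin{proof}
Match the eigenvalues of $W$ and $\tilde W$ optimally. The differences of angles $\delta_j\in[-\pi,\pi]$ satisfy $\sum|\delta_j|\le N\eta$ and $\sum\delta_j=2\pi m$ with $m\in\Z$, $|m|\le N\eta/2\pi$. Changing $|m|$ of them by $2\pi$ makes the sum zero and leaves $\sum\delta_j^2\le CN\eta$. Hence, after conjugation, $\mathrm{dist}(W,\tilde W)\le CN\sqrt\eta$, and likewise for $W',\tilde W'$. Since the Ricci curvature is nonnegative, the Li--Yau inequality \cite{LY} gives
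\[
\mathsf p_t(Q)\le \mathsf p_{t+s}(\tilde Q)\,(1+s/t)^{(\dim G)/2}\exp\big(\mathrm{dist}(Q,\tilde Q)^2/2s\big).
\]
We use this in \eqref{e:K} with $s=\sqrt\eta$. For the last claim take $\eta=\pi$ and integrate over $\tilde W'$.
\end{proof}

For a Borel set $A\subset G^\Lambda$, let $Z^A(t)$ be the integral \eqref{e:Z} restricted to $W\in A$.

\begin{lemma}\label{lem:rep}
If $A$ has positive measure, then
\begin{equation}\label{e:comp}
\Big|\log Z^A(t)-\log\int_A\prod_{(x,y)\in E^+}K_t(W_x,W_y)\,\dif W\Big|\le C|\kappa|t\,\cN .
\end{equation}
The limit $\varphi(t)$ exists. The measure $\mu_{L,t}$ is reflection positive with respect to all coordinate hyperplanes through sites.
\end{lemma}

\begin{proof}
By the Feynman--Kac formula, \eqref{e:Z} is an integral over the $W_x$ and over one path $U_e$ for each edge $e=(x,y)$. The path starts at a Haar distributed point $Q_e$ and is an unnormalized Brownian bridge from $Q_e$ to $W_xQ_eW_y^{-1}$. This path measure has total mass $K_t(W_x,W_y)$. The remaining weight is $\exp(-\int_0^tV(U_\tau)\dif\tau)$, and $|V|\le C|\kappa|\cN$. This proves \eqref{e:comp}.

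For fixed $N$ and $t$, the kernel $K_t$ is bounded above and below. So deleting an edge, together with the plaquettes that contain it, changes $\log Z_L$ by a bounded amount. The usual subadditivity argument gives the limit.

Reversing $e$ replaces $U_e$ by $U_e^{-1}$ and exchanges $W_x$ and $W_y$, which preserves the path measure. Every edge and every plaquette lies in one of the two closed halves determined by a reflection through sites. Given the variables in the reflection planes, the two halves are therefore independent mirror images, and this implies reflection positivity.
\end{proof}

\section{Polyakov loop SDE}\label{sec:SDE}

We now study the single function $K_t(W)$ through the dynamic \eqref{e:BM}.

\begin{lemma}\label{lem:loop}
Along \eqref{e:BM} we have, for $k\ge1$ in the first identity and $k,l\in\Z$ in the second,
\begin{equation}\label{e:loop}
\cL u_k=-\frac k2u_k-\frac k2\sum_{j=1}^{k-1}u_ju_{k-j}+\frac{k^2}{2N^2}u_k,\qquad
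\dif\langle u_k,u_l\rangle=\frac{kl}{N^2}(u_ku_l-u_{k+l})\,\dif t .
\end{equation}
Equivalently, on class functions written in terms of distinct eigenangles $\theta_j$,
\begin{equation}\label{e:dyson}
\cL=\frac1{2N}\big(\Delta_\theta-\nabla_\theta\mathcal U\cdot\nabla_\theta\big),\qquad
\mathcal U=-2\sum_{i<j}\log\Big|\sin\frac{\theta_i-\theta_j}2\Big| ,
\end{equation}
where derivatives are taken along the hyperplanes $\sum\theta_j\in2\pi\Z$.
\end{lemma}

\begin{proof}
Apply It\^o's product rule to $\Tr(W^k)$. The drifts of the $k$ factors give $-\frac k2(1-N^{-2})\Tr W^k$. The pairs of factors give $\frac k2\sum_{j=1}^{k-1}\sum_a\Tr(v_aW^jv_aW^{k-j})$. The covariation of $\Tr W^k$ and $\Tr W^l$ is $kl\sum_a\Tr(v_aW^k)\Tr(v_aW^l)\,\dif t$. Now \eqref{e:magic} gives \eqref{e:loop}.

With $z_j=e^{i\theta_j}$ we have $\cot\frac{\theta_j-\theta_l}2=i\frac{z_j+z_l}{z_j-z_l}$. Using this, one checks that the operator \eqref{e:dyson} satisfies the same two identities. These determine a diffusion operator on class functions. The form \eqref{e:dyson} is due to Dyson \cite{Dys}.
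\end{proof}

The first upper bound holds for all $W$. It has the form predicted by the linear part of \eqref{e:loop}, but with half the rate.

\begin{lemma}\label{lem:glob}
For $t\ge1$ and $W\in G$,
\[
K_t(W)\le C\exp\Big(N^2\sum_{k\ge1}\gamma(e^{-kt/4})\frac{|u_k(W)|^2}k\Big).
\]
\end{lemma}

\begin{proof}
Normalize each highest weight by $\lambda_{\lfloor N/2\rfloor+1}=0$. Its positive entries and the moduli of its negative entries form two partitions $\lambda^+$ and $\lambda^-$, each with at most $N/2$ rows. A column of height $j$ in either of them contributes $j(N-j)\ge jN/2$ to the last sum in \eqref{e:cas}. Hence $e^{-tc_\lambda}\le q^{|\lambda^+|+|\lambda^-|}$ with $q=e^{-t/4}$.

Koike's formula \cite{Koi} expresses the character through skew Schur functions:
\[
\chi_\lambda(W)=\sum_\zeta(-1)^{|\zeta|}s_{\lambda^+/\zeta}(W)\,s_{\lambda^-/\zeta'}(W^{-1}).
\]
Regard Schur functions as polynomials in $y_k=\Tr W^k/\sqrt k$. Skewing by the $k$th power sum is the operator $\sqrt k\,\partial_{y_k}$. So the dual Cauchy identity \cite[Ch.~I]{Mac} turns Koike's formula into
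\[
\chi_\lambda=\exp\Big(-\sum_k\partial_{y_k}\partial_{\bar y_k}\Big)\big[s_{\lambda^+}(y)\,s_{\lambda^-}(\bar y)\big].
\]
The right side is defined for every pair of partitions, and we bound $K_t(W)$ by summing over all pairs. In each degree, the Schur functions are related to the monomials $\prod_ky_k^{m_k}/\sqrt{m_k!}$ by an orthogonal matrix. With the complex Hermite polynomials $H_{m,n}(y)=e^{-\partial_y\partial_{\bar y}}y^m\bar y^n$, Mehler's formula gives
\[
K_t(W)\le\prod_{k\ge1}\sum_{m,n\ge0}\frac{q^{k(m+n)}}{m!\,n!}|H_{m,n}(y_k)|^2=\prod_{k\ge1}\frac{\exp(\gamma(q^k)|y_k|^2)}{1-q^{2k}} .\qedhere
\]
\end{proof}

The loss of a factor two matters only for $k=1$. To remove it, we show that the curvature of the dynamic is almost doubled when the Polyakov loops are small.

\begin{lemma}\label{lem:LSI}
For every $\alpha\in(0,1)$ there is $b_\alpha>0$ such that, for large $N$ and every smooth positive class function $g$ on $G$,
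\begin{equation}\label{e:LSI}
\Ent(g^2)\le\frac4\alpha\int\Gamma(g)+e^{-b_\alpha N^2}\|\Gamma(g)\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be a smooth class function and $v=\nabla_\theta F$, so that $\sum v_j=0$. By \eqref{e:dyson},
\[
\Gamma(F)=\frac{|v|^2}{2N},\qquad
\Gamma_2(F)\ge\frac{\nabla^2\mathcal U(v,v)}{4N^2},\qquad
\nabla^2\mathcal U(v,v)=\frac14\sum_{i\ne j}\frac{(v_i-v_j)^2}{\sin^2((\theta_i-\theta_j)/2)} .
\]
We bound $\sin^{-2}(\theta/2)$ from below by
\[
a(\theta)=\sum_{m=0}^{M-1}\cos^{2m}(\theta/2)=\sum_{|l|<M}a_le^{il\theta}.
\]
The coefficients $a_l=a_{-l}$ are nonnegative, are decreasing in $|l|$, and sum to $M$. Moreover $a_0-a_1$ is the mean of $(1-\cos\theta)a(\theta)=2(1-\cos^{2M}(\theta/2))$. Fix $M$ with $a_0-a_1>2\alpha$.

Let $\eta=\max_{1\le l\le2M}|u_l(W)|$. Then $\sum_ja(\theta_i-\theta_j)\ge N(a_0-M\eta)$ for each $i$. The Gram matrix of the vectors $(e^{il\theta_j})_j$, $|l|<M$, has entries $Nu_{l-l'}$, so its norm is at most $N(1+2M\eta)$. Since $\sum v_j=0$,
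\[
\nabla^2\mathcal U(v,v)\ge\frac12\Big(\sum_{i,j}v_i^2a(\theta_i-\theta_j)-\sum_{l\ne0}a_l\Big|\sum_jv_je^{il\theta_j}\Big|^2\Big)
\ge\frac N2\big(a_0-a_1-3M^2\eta\big)|v|^2 .
\]
Thus $\Gamma_2(F)\ge\frac\alpha2\Gamma(F)$ almost everywhere outside the set $\mathcal B=\{\eta\ge\eta_0\}$, where $\eta_0>0$ depends only on $\alpha$. On $\mathcal B$ we still have $\Gamma_2\ge0$. By \eqref{e:LDP}, $8\sigma(\mathcal B)\le e^{-b_\alpha N^2}$ for some $b_\alpha>0$ and large $N$.

We now follow the Bakry--\'Emery argument. Put $f_\tau=P_\tau g^2$ and $J(\tau)=\int f_\tau\Gamma(\log f_\tau)$. Then $\Ent(g^2)=\int_0^\infty J$ and $J(0)=4\int\Gamma(g)$. By \eqref{e:grad},
\[
J'(\tau)=-2\int f_\tau\Gamma_2(\log f_\tau)\le-\alpha J(\tau)+4\alpha\,\sigma(\mathcal B)\,e^{-\tau/2}\|\Gamma(g)\|_\infty .
\]
Integrating over $\tau\in(0,\infty)$ gives \eqref{e:LSI}.
\end{proof}

It is convenient to state the consequence in terms of
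\[
\cK_t(\rho)=\lim_{\eta\downarrow0}\limsup_{N\to\infty}N^{-2}\log\sup_{W\in B(\rho,\eta)}K_t(W).
\]

\begin{lemma}\label{lem:loc}
Let $\alpha\in(0,1)$ and $t\ge1$. If $\Sigma(\rho)\le b_\alpha/4$, then $\cK_t(\rho)\le\gamma(e^{-\alpha t/2})\Sigma(\rho)$.
\end{lemma}

\begin{proof}
Fix a small $\eta$, let $\phi=\psi_{\rho,\eta}^2$ as in \eqref{e:cut}, and put $m=\int\phi$. By \eqref{e:LDP}, $m\ge\exp(-N^2(\Sigma(\rho)+o(1)))$. We run Gross's proof of hypercontractivity \cite{Gro} with \eqref{e:LSI}. For $s=t+\sqrt{3\eta}$ and $0<\tau\le s/2$, set
\[
p(\tau)=1+e^{\alpha(\tau-s/2)},\qquad g=(P_\tau\phi)^{p(\tau)/2}.
\]
Since $\phi\le1$ and $1<p\le2$, \eqref{e:grad} gives $\Gamma(g)\le C\eta^{-2}$. Jensen's inequality gives $\int g^2\ge m^2$. As $p'=\alpha(p-1)$,
\[
\frac{\dif}{\dif\tau}\log\|P_\tau\phi\|_{p(\tau)}=\frac{p'}{p^2\int g^2}\Big(\Ent(g^2)-\frac4\alpha\int\Gamma(g)\Big)\le C\eta^{-2}m^{-2}e^{-b_\alpha N^2}=o(1).
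\]
Hence, for large $N$,
\[
\int\phi\,P_s\phi=\|P_{s/2}\phi\|_2^2\le2\|\phi\|_{p(0)}^2\le2m^{2/p(0)} .
\]
For $W\in B(\rho,\eta)$, average Lemma~\ref{lem:har} over $\tilde W,\tilde W'$ with the weight $\phi(\tilde W)\phi(\tilde W')/m^2$. This gives
\[
K_t(W)\le2e^{C\sqrt\eta N^2}m^{2/p(0)-2}=2e^{C\sqrt\eta N^2}m^{-\gamma(e^{-\alpha s/2})}.
\]
Let $N\to\infty$ and then $\eta\to0$.
\end{proof}

The next lemma shows that the bound of Lemma~\ref{lem:loc} cannot hold for all $\rho$. The gain comes from the splitting term $u_1^2$ in the equation for $u_2$.

\begin{lemma}\label{lem:lower}
There are $h_0\in(0,1]$ and $c_1>0$, depending only on $d$, such that for large $N$ and all $t\le t_H+3h_0$,
\[
\int_GK_t(W)^d\,\dif W\ge e^{c_1N^2}.
\]
\end{lemma}

\begin{proof}
By monotonicity it is enough to treat one $t>t_H$. We may work on $U(N)$. Indeed, the weight $\lambda+m(1,\dots,1)$ of $U(N)$ has eigenvalue $c_\lambda+\frac12(m+\sum\lambda_i/N)^2$. Summing over $m\in\Z$ shows that the diagonal kernel of $U(N)$ at $e^{i\theta}W$ is at most $CK_t(W)$, for $W\in SU(N)$.

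We first recall a standard variational bound; compare \cite{GLR}. Let $T=t/2$. Let $(g_\tau)_{|\tau|\le T}$ be smooth nonnegative class functions with $\int g_\tau^2=1$ and $g_{-T}=g_T=g$. Suppose that the density $g_\tau^2$ is transported by smooth vector fields $b_\tau$, and put
\[
\mathcal A=\int_{-T}^T\int\Big(\frac12g_\tau^2|b_\tau|^2+\Gamma(g_\tau)\Big)\dif W\,\dif\tau .
\]
For $\zeta>0$ the function $\ell_\tau=\log P_{\tau+T}(g+\zeta)$ solves $\partial_\tau\ell=\cL\ell+\Gamma(\ell)$. Therefore
\[
\frac{\dif}{\dif\tau}\int g_\tau^2\ell_\tau=\int\Big(\langle g_\tau b_\tau-\nabla g_\tau,\,g_\tau\nabla\ell_\tau\rangle+\frac12|g_\tau\nabla\ell_\tau|^2\Big)\ge-\frac12\int|g_\tau b_\tau-\nabla g_\tau|^2 .
\]
The cross term $\int g_\tau\langle b_\tau,\nabla g_\tau\rangle$ equals $\frac12\partial_\tau\Ent(g_\tau^2)$, so it integrates to zero. Hence $\int g^2(\ell_T-\ell_{-T})\ge-\mathcal A$. Jensen's inequality and $\zeta\to0$ give $\int gP_tg\ge e^{-\mathcal A}$. On the other hand, \eqref{e:CS} and Cauchy--Schwarz give $\int gP_tg\le\int_{\mathrm{supp}\,g}K_t(W)\dif W$. By H\"older's inequality,
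\begin{equation}\label{e:var}
\log\int K_t(W)^d\,\dif W\ge-d\,\mathcal A-(d-1)\log\sigma(\mathrm{supp}\,g).
\end{equation}

Next we choose $g_\tau$. Let $a_1(\tau)$ and $a_2(\tau)$ be small smooth even functions, and define
\[
\Psi_\tau(\theta)=\theta+2a_1\sin\theta+a_2\sin2\theta,\qquad
w=2a_1\cos\theta+2a_2\cos2\theta,\qquad \hat w=2a_1\sin\theta+2a_2\sin2\theta .
\]
Then $\Psi_\tau$ is a diffeomorphism of the circle with $\Psi_\tau'=1+w$. Acting on eigenvalues, it defines a diffeomorphism of $U(N)$. By Weyl's formula, the image of the Haar measure under $\Psi_\tau^{-1}$ has the smooth positive density
\[
f_\tau=\prod_j\Psi_\tau'(\theta_j)\prod_{i<j}\frac{\sin^2((\Psi_\tau(\theta_i)-\Psi_\tau(\theta_j))/2)}{\sin^2((\theta_i-\theta_j)/2)} .
\]
Let $\psi$ be the cutoff \eqref{e:cut} around the uniform measure, so that $\int\psi^2\to1$. We take $g_\tau=(\psi\circ\Psi_\tau)f_\tau^{1/2}/\|\psi\|_2$. Under $g_\tau^2$, and also under $f_\tau$, the measure $\rho_W$ converges in probability to $(1+w)\dif\theta/2\pi$.

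The eigenangles move with velocity $-\partial_\tau\Psi_\tau/(1+w)$, and $|b_\tau|^2$ is $N$ times the sum of the squared velocities. Also,
\[
\frac1N\partial_j\log f_\tau=\int\Big(\Psi_\tau'(\theta_j)\cot\frac{\Psi_\tau(\theta_j)-\Psi_\tau(\theta)}2-\cot\frac{\theta_j-\theta}2\Big)\rho_W(\dif\theta)+O(N^{-1}).
\]
The integrand is smooth, since the two poles cancel. Against the limiting measure, the principal values of its two terms are $0$ and $\hat w(\theta_j)$. For fixed $\eta$ the derivatives of the cutoff contribute $o(N^2)$ to $\mathcal A$. Writing $\langle\cdot\rangle$ for the mean over $\theta$, we obtain
\[
\limsup_{N\to\infty}\frac{\mathcal A}{N^2}\le\mathcal S:=\int_{-T}^T\Big\langle\frac{(\partial_\tau\Psi_\tau)^2}{2(1+w)}+\frac{(1+w)\hat w^2}8\Big\rangle\dif\tau .
\]
On the support of $g$ we have $|u_1-a_1(T)|\le C\eta$. Using \eqref{e:LDP} in \eqref{e:var} and letting $\eta\to0$,
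\begin{equation}\label{e:var2}
\liminf_{N\to\infty}N^{-2}\log\int K_t(W)^d\,\dif W\ge(d-1)a_1(T)^2-d\,\mathcal S .
\end{equation}

It remains to compute. If $a_1$ is of order $\epsilon$ and $a_2$ is of order $\epsilon^2$, the integrand of $\mathcal S$ equals
\[
\dot a_1^2+\frac{a_1^2}4+\frac{\dot a_2^2+a_2^2}4+\Big(\dot a_1^2+\frac{a_1^2}4\Big)a_2-a_1\dot a_1\dot a_2+a_1^2\dot a_1^2+O(\epsilon^5).
\]
We take
\[
a_1=\epsilon\cosh\frac\tau2,\qquad a_2=\epsilon^2\beta,\qquad\beta=\frac12\big(\tau\sinh\tau-T\tanh T\cosh\tau\big),
\]
so that $\ddot\beta-\beta=\cosh\tau$ and $\beta(\pm T)=0$. The terms of order $\epsilon^2$ integrate to $a_1(T)^2\tanh(T/2)$. After integration by parts, the coefficient of $\epsilon^4$ is
\[
\int_{-T}^T\Big(\frac{\dot\beta^2+\beta^2+\beta\cosh\tau-\dot\beta\sinh\tau}4+\frac{\sinh^2\tau}{16}\Big)\dif\tau
=\int_{-T}^T\Big(\frac{\beta\cosh\tau}4+\frac{\sinh^2\tau}{16}\Big)\dif\tau=-\frac{T^2\tanh T}8 .
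\]
For the last equality we used $\int\sinh^2\tau=\sinh T\cosh T-T$ and $\int\beta\cosh\tau=\frac14(T-\sinh T\cosh T)-\frac12T^2\tanh T$. So the right side of \eqref{e:var2} equals
\[
a_1(T)^2\big(d-1-d\tanh(T/2)\big)+\frac d8\,T^2\tanh(T)\,\epsilon^4+O(\epsilon^5).
\]
At $T=t_H/2$ we have $\tanh(T/2)=(d-1)/d$, and the expression is positive for small $\epsilon$. Fix such an $\epsilon$. By continuity the right side of \eqref{e:var2} stays positive for slightly larger $T$.
\end{proof}

\section{Yang--Mills semigroup}\label{sec:semi}

To compare the energies of the two phases we need the derivative of the restricted partition functions $Z^A$. These need not be log-convex in $t$. The following substitute is uniform in $N$ and $L$. Its proof combines Bismut's form of integration by parts \cite{Bis84} with \eqref{e:magic}.

\begin{lemma}\label{lem:semi}
There is $C_0=C_0(d)$ such that, for $|\kappa|\le1$, $t>1$ and every $A\subset G^\Lambda$ of positive measure, the function $g_A=\cN^{-1}\log Z^A$ satisfies
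\[
g_A'\ge-C_0,\qquad g_A''\ge-C_0(g_A'+C_0).
\]
Consequently, for $0<h\le1$ with $t-h>1$,
\begin{equation}\label{e:slope}
e^{-C_0h}\Big(\frac{g_A(t)-g_A(t-h)}h+C_0\Big)\le g_A'(t)+C_0\le e^{C_0h}\Big(\frac{g_A(t+h)-g_A(t)}h+C_0\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathfrak q=\mfg^{E^+}$. Let $D_i$ be the right-invariant vector fields on $\cQ$ given by an orthonormal basis of $\mathfrak q$, and put $\cD=\sum_iD_i^2$, so that $H=-\cD/2+V$. Let $U$ solve $\dif U=\dif B\circ U$ on $\cQ$ with $U_0=Q$. Then
\[
k_t(Q,Q')=\E\big[e^{-\int_0^1V(U_\tau)\dif\tau}k_{t-1}(U_1,Q')\big].
\]
Write $\hat\E$ for the expectation tilted by this integrand.

For $X\in\mathfrak q$, It\^o's formula shows that $e^{(1-\tau)X}U_\tau$ solves the same equation, driven by $\tilde B_\tau-\tau X$, where $\dif\tilde B=\mathrm{Ad}(e^{(1-\tau)X})\dif B$. The process $\tilde B$ is a Brownian motion and $\langle X,\tilde B_1\rangle=\langle X,B_1\rangle$. By Girsanov's theorem,
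\begin{equation}\label{e:gir}
\frac{k_t(e^XQ,Q')}{k_t(Q,Q')}=\hat\E\,e^{\Xi(X)},\qquad
\Xi(X)=\langle X,B_1\rangle-\frac{|X|^2}2-\int_0^1\big(V(e^{(1-\tau)X}U_\tau)-V(U_\tau)\big)\dif\tau .
\end{equation}

In what follows, $\nabla$ and $\Delta$ applied to $\Xi$ are flat derivatives in $X$, evaluated at $X=0$. We claim that
\begin{equation}\label{e:Xi}
\|\nabla^2\Xi\|_{\rm op}\le C,\qquad|\Delta\Xi|+|\nabla\Delta\Xi|^2+|\Delta^2\Xi|\le C\cN .
\end{equation}
Only the last term of $\Xi$ needs comment. It is a sum of plaquette terms, and each edge occurs in $2(d-1)$ of them. A function $F(X)=N\Re\,\Tr((e^{sX}U)_p)$ with $0\le s\le1$ has $|F|\le N^2$, gradient at most $2N$ and Hessian norm at most $4$. It involves four different edges. For one edge, \eqref{e:magic} shows that $\Delta e^X$ and $\Delta^2e^X$ at $X=0$ are multiples of $I$, and that $\partial_a\Delta e^X$ is a multiple of $v_a$, all with coefficients of modulus at most one. So $|\Delta F|+|\Delta^2F|\le CN^2$ and $|\nabla\Delta F|\le CN$. This proves \eqref{e:Xi}. In the same way $|V|+|\nabla V|^2+|\cD V|\le C\cN$.

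Put $\xi=\nabla\Xi$ and $\Theta=|\xi|^2+\Delta\Xi$. At $X=0$ we have $\Delta e^\Xi=\Theta$ and $\Delta^2e^\Xi=\Theta^2+R$, where
\[
R=4\langle\xi,\nabla^2\Xi\,\xi\rangle+4\langle\xi,\nabla\Delta\Xi\rangle+2|\nabla^2\Xi|^2_{\rm HS}+\Delta^2\Xi,\qquad|R|\le C(|\xi|^2+\cN).
\]
Flat derivatives of the left side of \eqref{e:gir} are symmetrized products of the $D_i$. The identity $\sum_a\mathrm{ad}(v_a)^2=-2$ gives $\sum_{i,j}D_iD_jD_iD_j=\cD^2+\cD$. Hence $\Delta$ corresponds to $\cD$, and $\Delta^2$ corresponds to $\cD^2+\cD/3$. With $k=k_t(\cdot,Q')$, we obtain
\[
\nabla k/k=\hat\E\xi,\qquad\cD k/k=\hat\E\Theta,\qquad\cD^2k/k=\hat\E[\Theta^2+R-\Theta/3].
\]
Let $Y=\Theta/2-V(Q)$. Then $|\xi|^2\le2Y+C\cN$ and $\partial_tk/k=\hat\E Y\ge-C\cN$. Moreover
\begin{align*}
\frac{\partial_t^2k}k=\frac{H^2k}k&=\frac{\cD^2k}{4k}-V\frac{\cD k}k-\frac{\langle\nabla V,\nabla k\rangle}k-\frac{\cD V}2+V^2\\
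&\ge\hat\E Y^2-C(\hat\E|\xi|^2+\cN)\ge\Big(\frac{\partial_tk}k\Big)^2-C\Big(\frac{\partial_tk}k+C\cN\Big).
\end{align*}
Now set $Q'=W\cdot Q$, multiply by $k$, and integrate over $Q\in\cQ$ and $W\in A$. By Cauchy--Schwarz, $\int(\partial_tk)^2/k\ge(\partial_tZ^A)^2/Z^A$. This gives the two differential inequalities. They say that $e^{C_0t}(g_A'+C_0)$ is nonnegative and nondecreasing, and \eqref{e:slope} follows by integration.
\end{proof}

\section{Proof of the main theorem}\label{sec:pf}

The proof has four steps. In Step 1 we divide $G$ into a cold, an intermediate and a hot region, and estimate the corresponding one-site integrals by Section~\ref{sec:SDE}. In Step 2 we pass from these integrals to the lattice. In Step 3 a chessboard estimate shows that, with high probability, almost all sites are cold or almost all sites are hot. In Step 4 we use Lemma~\ref{lem:semi} to show that these two events have different energies.

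\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $h_0$ from Lemma~\ref{lem:lower}, and put $t_0=t_H+h_0$ and $t_1=t_H+2h_0$. Choose $t_*>t_1+h_0$ with $d\gamma(e^{-t_*/4})\le1/2$, and put $t_2=t_*+1$. For $A\subset G$ define
\[
f_A(t)=N^{-2}\log\int_AK_t(W)^d\,\dif W,\qquad f=f_G .
\]
These functions are convex and decreasing, and $0\le f\le C$ for $t\ge1$.

\medskip

{\sc Step 1.} In this step we estimate $f_A$. Let $\mathcal F$ be a closed set of probability measures on the circle. Covering $\mathcal F$ by finitely many small balls and using \eqref{e:LDP}, we get
\begin{equation}\label{e:varad}
\limsup_{N\to\infty}f_{\{\rho_W\in\mathcal F\}}(t)\le\sup_{\rho\in\mathcal F}\big(d\,\cK_t(\rho)-\Sigma(\rho)\big).
\end{equation}
Recall that $d\gamma(e^{-t_H/2})=1$. Hence $c_2=1-d\gamma(e^{-t_0/2})$ is positive, and Lemma~\ref{lem:glob} gives
\[
d\,\cK_{t_0}(\rho)-\Sigma(\rho)\le d|u_1(\rho)|^2-c_2\Sigma(\rho).
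\]
Fix $\alpha<1$ with $\alpha t_0>t_H$, and define $r>0$ by $dr^2=c_2b_\alpha/8$. Suppose that $|u_1(\rho)|\le r$. If $\Sigma(\rho)\ge b_\alpha/4$, the last bound is at most $-c_2\Sigma(\rho)/2$. If $\Sigma(\rho)\le b_\alpha/4$, we use Lemma~\ref{lem:loc} instead. In both cases, with $c_3=c_3(d)>0$,
\[
d\,\cK_{t_0}(\rho)-\Sigma(\rho)\le-c_3\Sigma(\rho)\le-c_3|u_1(\rho)|^2 .
\]
Lemma~\ref{lem:glob} also gives $d\,\cK_{t_*}-\Sigma\le-\Sigma/2$ everywhere.

For $0<\delta<r$ we call the sets
\[
\sC=\{|u_1|\le\delta\},\qquad\sM=\{\delta<|u_1|<r\},\qquad\sH=\{|u_1|\ge r\}
\]
cold, intermediate and hot. By \eqref{e:varad} and monotonicity in $t$,
\begin{equation}\label{e:f1}
\sup_{t\ge t_0}f_\sC(t)\le o(1),\qquad\sup_{t\ge t_0}f_\sM(t)\le-c_3\delta^2+o(1),\qquad\sup_{t\ge t_*}f_\sH(t)\le-r^2/2+o(1).
\end{equation}
For large $N$ we thus have $f_\sH(t_2+1)\le-r^2/4$. Using convexity between $t$ and $t_2+1$, together with $f_\sH\le f$ and $f\ge0$, we find
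\begin{equation}\label{e:f2}
f_\sH(t+h)\le f(t)-c_4h,\qquad t\in[t_1,t_2],\quad h\in[0,1],\qquad c_4=\frac{r^2}{4(t_2+1)} .
\end{equation}
We will prove the theorem with $c=c_4/2$, which does not depend on $\delta$.

\medskip

{\sc Step 2.} In this step we bound the partition functions on $\Lambda$. From now on $\eps=\eps(N,\kappa,\delta)>0$ is a number that tends to $0$ as $N\to\infty$ and $\kappa\to0$. It is chosen large enough to dominate the error terms below, all of which are uniform in $L$ and in $t\in[t_0,t_2+1]$. We always take $N$ large and $|\kappa|$ small, depending on $d$ and $\delta$. We first claim that
\begin{equation}\label{e:low}
\cN^{-1}\log Z_L(t)\ge f(t)-\eps .
\end{equation}
Cover the probability measures on the circle by $n(\eta)$ Borel sets of diameter at most $\eta$, and let $s=t-\sqrt\eta$. One of these sets has a preimage $A\subset G$ with
\[
\sigma(A)\sup_AK_s^d\ge e^{N^2f(s)}/n(\eta)\ge e^{N^2f(t)}/n(\eta).
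\]
By Lemma~\ref{lem:har}, $K_t(W,W')\ge e^{-C\sqrt\eta N^2}\sup_AK_s$ for all $W,W'\in A$. Restrict every $W_x$ to $A$ and use \eqref{e:comp}. Since $\eta$ is arbitrary, \eqref{e:low} follows.

For the upper bound, let $A=\prod_xA_x$. To each edge $e=(x,y)$ assign two times $t_{x,e}$ and $t_{y,e}$ with mean $t$. We apply \eqref{e:comp}, then \eqref{e:CS} on each edge, and then H\"older's inequality to the $2d$ factors at each site. This gives
\begin{equation}\label{e:up}
\log Z^A(t)\le\eps\cN+N^2\sum_x\frac1{2d}\sum_{e\ni x}f_{A_x}(t_{x,e}).
\end{equation}

Let $n_\sC$ and $n_\sH$ be the fractions of sites that are cold and hot. Define the disjoint events
\[
A_{\rm c}=\{n_\sC\ge1-1/N\},\qquad A_{\rm h}=\{n_\sH\ge1-1/N\},\qquad A_{\rm o}=(A_{\rm c}\cup A_{\rm h})^c,
\]
and write $g_{\rm c},g_{\rm h},g_{\rm o}$ for the corresponding functions of Lemma~\ref{lem:semi}. Sum \eqref{e:up} over the at most $2^{|\Lambda|}$ choices of exceptional sites, using $f\le C$ at those sites. By \eqref{e:f1} and \eqref{e:f2},
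\begin{equation}\label{e:g}
\begin{gathered}
g_{\rm c}(t)\le C\eps\quad(t_0\le t\le t_2),\qquad g_{\rm h}(t)\le-r^2/2+C\eps\quad(t_*\le t\le t_2),\\
g_{\rm h}(t+h)\le f(t)-c_4h+C\eps\quad(t_1\le t\le t_2,\ 0\le h\le1).
\end{gathered}
\end{equation}

\medskip

{\sc Step 3.} In this step we show that, uniformly in $L$ and $t\in[t_1,t_2]$,
\begin{equation}\label{e:gap}
\mu_{L,t}(A_{\rm o})=o(1).
\end{equation}
Call a unit cube good if its corners are all cold or all hot, and bad otherwise. A bad cube shows one of at most $3^{2^d}$ patterns of the labels $\sC,\sM,\sH$. Fix such a pattern, extend it to $\Lambda$ by reflections, and let $A$ be the resulting product event.

If the pattern contains $\sM$, we use \eqref{e:up} with all times equal to $t$. At least $2^{-d}|\Lambda|$ sites then contribute at most $f(t)-c_3\delta^2+\eps$, and the others contribute at most $f(t)$.

Otherwise some edge of the cube joins a hot corner to a cold one. On every such edge of $\Lambda$ we assign $t+h_0$ to the hot end and $t-h_0\ge t_0$ to the cold end. Cold sites contribute at most $\eps\le f(t)+\eps$, and hot sites at most $f(t)$. By \eqref{e:f2}, at least $2^{-d}|\Lambda|$ hot sites contribute at most $f(t)-c_4h_0/2d$.

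In both cases \eqref{e:low} gives $\mu_{L,t}(A)\le e^{-c_5\cN}$, with $c_5=c_5(d,\delta)>0$. By Lemma~\ref{lem:rep} the chessboard estimate applies \cite{FILS,Bis09}. It states that the probability of prescribed patterns on distinct cubes is at most the product of the numbers $\mu_{L,t}(A)^{1/|\Lambda|}$ over these patterns. Hence any $m$ distinct cubes are all bad with probability at most $p^m$, where
\[
p=3^{2^d}e^{-c_5N^2}.
\]

We now use a Peierls argument. Label each cube by its lowest corner. Let $x$ and $y$ differ in one coordinate, by at most $L/2$. Consider a two-dimensional layer of cubes containing the segment from $x$ to $y$, extended periodically to $\Z^2$. Two cubes are adjacent if they share a vertex. For $z$ on the segment let $\ell(z)=\min(|z-x|,|z-y|)\le L/4$. The probability that some such $z$ starts a self-avoiding path of $\ell(z)+1$ bad cubes in the layer is at most
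\[
2\sum_{\ell\ge0}8^\ell p^{\ell+1}\le4p .
\]
Suppose that there is no such path. Then the cubes $x$ and $y$ are good. A cluster of bad cubes that meets the segment at $z$ stays within sup-distance $\ell(z)-1$ of $z$, so it surrounds neither $x$ nor $y$. Following the segment, and going round the outer boundary of each cluster, we join $x$ to $y$ by good cubes. Adjacent good cubes have the same type, so the sites $x$ and $y$ are both cold or both hot.

Any two sites are joined by at most $d$ such segments. Averaging over $x$ and $y$, the expectation of $n_\sC^2+n_\sH^2$ is at least $1-4dp$. Since $n_\sC^2+n_\sH^2\le\max(n_\sC,n_\sH)$, Markov's inequality gives $\mu_{L,t}(A_{\rm o})\le4dNp$. This proves \eqref{e:gap}.

\medskip

{\sc Step 4.} In this final step we compare the energies. Let $t\in[t_1,t_2]$ and write $\mu=\mu_{L,t}$. If $\mu(A_{\rm h})\ge e^{-2|\Lambda|}$, then \eqref{e:low} gives $g_{\rm h}(t)\ge f(t)-C\eps$. If $\mu(A_{\rm c})\ge e^{-2|\Lambda|}$, it gives $g_{\rm c}(t)\ge-C\eps$. We insert these bounds and \eqref{e:g} into \eqref{e:slope}, with $h=\sqrt\eps$. The result is
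\begin{equation}\label{e:en}
\begin{aligned}
\mu(A_{\rm h})\ge e^{-2|\Lambda|}\quad&\Longrightarrow\quad-g_{\rm h}'(t)\ge c_4-C\sqrt\eps,\\
\mu(A_{\rm c})\ge e^{-2|\Lambda|}\quad&\Longrightarrow\quad-g_{\rm c}'(t)\le C\sqrt\eps .
\end{aligned}
\end{equation}
For any event $A$ of positive measure we have $g_A(t+1)\le C$ and $g_A(t)\ge-C+\cN^{-1}\log\mu(A)$. So Lemma~\ref{lem:semi} with $h=1$ also gives
\begin{equation}\label{e:rest}
\mu(A)\,|g_A'(t)|\le C\mu(A)\big(1+\cN^{-1}|\log\mu(A)|\big)\le C\mu(A)^{1/2}.
\end{equation}

Consider the smooth function
\[
\mathcal R(t)=\log\frac{\mu_{L,t}(A_{\rm h})}{\mu_{L,t}(A_{\rm c})}=\cN\big(g_{\rm h}(t)-g_{\rm c}(t)\big).
\]
By \eqref{e:gap}, $\mu(A_{\rm h})+\mu(A_{\rm c})\ge1/2$. For $t\le t_1+h_0$, Lemma~\ref{lem:lower}, \eqref{e:low} and \eqref{e:g} give $\mu(A_{\rm c})\le e^{-c_1\cN/2}$, so $\mathcal R(t)>0$. For $t\ge t_*$, \eqref{e:low} and \eqref{e:g} give $\mu(A_{\rm h})\le e^{-r^2\cN/4}$, so $\mathcal R(t)<0$. Whenever $|\mathcal R(t)|\le|\Lambda|$, both hypotheses in \eqref{e:en} hold, and therefore $\mathcal R'(t)\le-c_4\cN/2\le-|\Lambda|$.

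It follows that $\mathcal R$ has exactly one zero $t^{(L)}$ in $[t_1,t_2]$, and that $t^{(L)}\in[t_1+h_0,t_*]$. It also follows that, for $0<\eta\le1$,
\[
\mu(A_{\rm c})\le e^{-\eta|\Lambda|}\ \text{ if }t\le t^{(L)}-\eta,\qquad
\mu(A_{\rm h})\le e^{-\eta|\Lambda|}\ \text{ if }t\ge t^{(L)}+\eta .
\]

Let $t_c$ be the limit of $t^{(L)}$ along a subsequence. Since $Z_L$ is the sum of the three restricted partition functions,
\[
N^{-2}e_L(t)=-\mu(A_{\rm h})g_{\rm h}'(t)-\mu(A_{\rm c})g_{\rm c}'(t)-\mu(A_{\rm o})g_{\rm o}'(t).
\]
For $t<t_c$ we have $\mu(A_{\rm c})\to0$ along the subsequence. So \eqref{e:gap}, \eqref{e:en} and \eqref{e:rest} give $\liminf_LN^{-2}e_L(t)\ge c_4/2=c$. For $t>t_c$ we have $\mu(A_{\rm h})\to0$, and the same estimates give $\limsup_LN^{-2}e_L(t)\le\delta$. By translation invariance,
\[
\mu(W_0\in\sH)\ge(1-1/N)\mu(A_{\rm h}),\qquad\mu(W_0\in\sC)\ge(1-1/N)\mu(A_{\rm c}).
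\]
This proves \eqref{e:hot} and \eqref{e:cold} along the subsequence.

Finally, convexity implies $e_L(t)\to-\varphi'(t)$ at every point where $\varphi$ is differentiable. At such points of $[t_1,t_2]$ we have shown that $-\varphi'\ge cN^2$ to the left of $t_c$, and $-\varphi'\le\delta N^2$ to the right. Since $\delta<c$, this determines $t_c$ independently of the subsequence. Hence $t^{(L)}\to t_c$, the bounds \eqref{e:hot} and \eqref{e:cold} hold along the full sequence, and $\varphi'(t_c+)-\varphi'(t_c-)\ge(c-\delta)N^2$.
\end{proof}

\end{document}
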